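\documentclass[a4paper,10pt,twoside,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\df}{\mathrm{d}}
\DeclareMathOperator{\Div}{div}

\title[Compact embedded $H$-surfaces with small $H$]{The classification of compact embedded surfaces with small constant mean curvature in $\s^2\times\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53A10; Secondary 53C30, 31C20}
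\keywords{Constant mean curvature surfaces, compact embedded surfaces, product spaces, uniqueness, logarithmic energy}

\begin{document}

\begin{abstract}
We classify the compact embedded surfaces in $\s^2\times\R$ with any fixed genus $g\geq2$ and sufficiently small constant mean curvature $H>0$, assuming no symmetry. They correspond bijectively to the critical points of a smooth perturbation of the logarithmic energy of $g+1$ points of the sphere. In particular, there is exactly one such surface of genus two and there are exactly two of genus three. We also prove that the moduli space of each genus is compact for $0<H<\frac12$, and that no embedded surface has the rotational symmetry of the genus $g$ examples of Manzano and Torralbo when $1+\frac2g\leq 4H^2\leq g$.
\end{abstract}

\maketitle

\section{Introduction}

By Alexandrov's theorem, round spheres are the only compact embedded surfaces with constant mean curvature $H$ ($H$-surfaces for short) in Euclidean space. Ambient spaces with some positive curvature contain many more, and the natural problem is then to list those of a given genus. In the three-sphere, embedded tori were classified by Brendle~\cite{Brendle} and by Andrews and Li~\cite{AL}, whereas higher genus has proved much harder.

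This paper deals with higher genus in $\s^2\times\R$. Here $H$-spheres are rotational~\cite{AR}, and there are embedded $H$-tori, both rotational and non-rotational~\cite{MT2}. Manzano and Torralbo~\cite{MT} constructed compact embedded $H$-surfaces $\Sigma_{H,2,g+1}$ with dihedral symmetry for every genus $g\geq2$ and every $0<H<\frac12$, as well as five families $\Sigma_{H,m,k}$ modelled on the Platonic solids. They suggested that the value $H=\frac12$ should matter for the classification, and asked whether their theorem extends to all $H>0$. The classification by genus is also singled out in the survey~\cite{CMT}. We know of no previous uniqueness result for $g\geq 2$.

We solve the classification problem for each $g\geq2$ when $H$ is small. Every compact connected embedded $H$-surface with $H>0$ has a horizontal slice of symmetry. Let $\M_g(H)$ be the set of those of genus $g$ for which this slice is $\s^2\times\{0\}$. The \emph{logarithmic energy} of a configuration $x=(x_1,\dots,x_n)$ of distinct points of $\s^2\subset\R^3$ is
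\[\E(x)=-\sum_{i<j}\log|x_i-x_j|.\]
Its critical points will be called \emph{equilibria}, and they form a compact set (Remark~\ref{rmk:compact}). Its minimizers are the subject of Smale's seventh problem~\cite{Smale}.

\begin{theorem}\label{thm:classification}
Let $g\geq2$ and $n=g+1$, and let $\K=\{\E\leq E\}$, where $E$ is larger than all critical values of $\E$. There is $H_0>0$ such that for each $0<H<H_0$ there is a smooth function $\E_H:\K\to\R$, invariant under $\mathrm O(3)$ and under permutations, with the following properties:
\begin{enumerate}
\item[(a)] $\E_H\to\E$ in $C^\infty(\K)$ as $H\to0$.
\item[(b)] There is an $\mathrm O(3)$-equivariant bijection $x\mapsto\Sigma_{H,x}$ from the critical points of $\E_H$, up to permutation, onto $\M_g(H)$.
\item[(c)] As $H\to0$, the surface $\Sigma_{H,x}$ tends to a double cover of $\s^2\times\{0\}$. Its dilation by $\frac1H$ about $(x_i,0)$ tends to a catenoid with vertical axis and neck radius $\frac4n$.
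\end{enumerate}
\end{theorem}

An equilibrium is \emph{nondegenerate} if the kernel of the Hessian of $\E$ consists of the infinitesimal rotations.

\begin{corollary}\label{cor:uniqueness}
The following statements hold if $H>0$ is small enough.
\begin{enumerate}
\item[(a)] Up to congruence, $\Sigma_{H,2,3}$ is the only compact embedded $H$-surface of genus two in $\s^2\times\R$.
\item[(b)] Up to congruence, there are exactly two of genus three. Their necks approach an equatorial square and a regular tetrahedron, so they are $\Sigma_{H,2,4}$ and $\Sigma_{H,3,3}$.
\item[(c)] Up to rotations, there is exactly one surface in $\M_g(H)$ with necks close to a given nondegenerate equilibrium. There are also surfaces in $\M_g(H)$ with necks close to a minimizer of $\E$.
\item[(d)] Given a finite group $G\subset\mathrm O(3)$ and a $G$-invariant set of $g+1\geq3$ points, there is a $G$-invariant surface in $\M_g(H)$ whose necks are permuted by $G$ like these points.
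\end{enumerate}
\end{corollary}

It is well known that balancing conditions govern catenoidal necks between nearby sheets, see Traizet~\cite{Traizet}. This idea underlies the doubling constructions of Butscher and Pacard~\cite{BP} and Kapouleas~\cite{Kapouleas}, and Chu and Stern~\cite{ChuStern} obtain minimal doublings from critical points of a Coulomb-type energy. The main point of Theorem~\ref{thm:classification} is that \emph{every} embedded surface is obtained, and is obtained once. The proof has two parts. An a priori analysis shows that the necks stay apart and have the same size. We then follow Douglas and Courant~\cite{Courant} in treating the conformal type as an unknown, which reduces the problem to a semilinear system on a sphere with small circular holes.

The second part of the paper concerns the value $H=\frac12$. Below it, surfaces of a given genus can only degenerate as $H\to 0$.

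\begin{theorem}\label{thm:compactness}
For every $g\geq0$ and every compact interval $I\subset(0,\frac12)$, the set $\bigcup_{H\in I}\M_g(H)$ is compact in the smooth topology.
\end{theorem}

This fails for intervals with $\frac12$ in their interior, since some of the tori in~\cite{MT2} converge to two tangent $\frac12$-spheres. Our last result shows that the dihedral family of~\cite{MT} cannot be extended to all $H>0$, for any genus. Each $\Sigma\in\M_g(H)$ is a bigraph over the complement of $g+1$ disks of $\s^2$, which we call its \emph{holes}. The holes of $\Sigma_{H,2,g+1}$ are permuted cyclically by a rotation.

\begin{theorem}\label{thm:gap}
If $g\geq2$ and $1+\frac2g\leq4H^2\leq g$, then no surface in $\M_g(H)$ is invariant under a rotation of $\s^2$ that permutes its holes cyclically.
\end{theorem}

Thus for each $H>\frac12$ this symmetry occurs for only finitely many genera, while for $H<\frac12$ it occurs for all of them. The proof adapts an idea of Gro\ss e-Brauckmann, Kusner and Sullivan~\cite{GKS}, who attach a spherical metric to a symmetric $H$-surface of $\R^3$ by projecting its conjugate.

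Two questions are not settled here. Our constant $H_0$ is not explicit, and we do not know whether Corollary~\ref{cor:uniqueness}(a) holds for all $H<\frac12$. Also, Theorem~\ref{thm:gap} uses the symmetry. We suspect that $\M_2(1/\sqrt2)$ is empty, but we have only proved that its elements have no symmetry of order three.

\section{Preliminaries}\label{sec:preliminaries}

Let $\Sigma\in\M_g(H)$ and $n=g+1$. By Alexandrov reflection, $\Sigma$ is the union of the graphs of $\pm u$ over the closure of a smooth domain $\Omega\subset\s^2$, and it meets $\s^2\times\{0\}$ orthogonally. The function $u$ is positive in $\Omega$, vanishes on $\partial\Omega$, and satisfies
\begin{equation}\label{eqn:cmc}
\Div\frac{\nabla u}{W}=-2H,\qquad W=\sqrt{1+|\nabla u|^2}.
\end{equation}
We write $\Sigma_+$ for the upper half of $\Sigma$, $h$ for the height function, and $\nu=1/W$ for the angle function of $\Sigma_+$. The holes $O_1,\dots,O_n$ are the components of $\s^2\setminus\Omega$, and $L_i$ and $A_i$ denote the perimeter and the area of $O_i$. Integrating~\eqref{eqn:cmc} against $1$ and against a truncation of $u$ gives
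\begin{equation}\label{eqn:flux}
\sum_iL_i=2H|\Omega|,\qquad\int_{\{a<u<b\}}\frac{|\nabla u|^2}{W}\leq8\pi H(b-a)\quad(0\leq a<b).
\end{equation}
We will combine the second formula with the elementary inequality
\begin{equation}\label{eqn:elementary}
|\nabla u|\leq\varepsilon+\frac2\varepsilon\,\frac{|\nabla u|^2}{W},\qquad0<\varepsilon\leq1.
\end{equation}

The function $Hh-\nu$ is subharmonic on $\Sigma_+$ and vanishes on its boundary, so $u\leq\frac1H$. As $W=\frac1W+\frac{|\nabla u|^2}W$, it follows from~\eqref{eqn:flux} that $\Sigma$ has area at most $24\pi$. For bounded $H$ and $g$, the monotonicity formula then bounds the area ratios of $\Sigma$. The Gau\ss\ equation and the Gau\ss--Bonnet formula bound $\int_\Sigma|S|^2$, where $S$ is the shape operator. We will use the following known facts.

\begin{enumerate}
\item[(i)] (See~\cite{CS,White}, and~\cite{BST} for $H>0$.) Consider a sequence of properly embedded surfaces in smoothly converging three-manifolds, with converging constant mean curvatures, locally bounded areas and bounded $\int|S|^2$. A subsequence converges smoothly, with finite multiplicity, away from a finite set. Around each of its points $P$, the limit consists of $m\geq1$ smooth ordered graphs through $P$ over a common tangent plane, counted with multiplicity. If $m=1$, then the convergence is smooth around $P$.
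\item[(ii)] (Schoen~\cite{Schoen}.) The ends of a properly embedded minimal surface of $\R^3$ with finite total curvature are asymptotic to planes or half-catenoids. If it is connected, then it is a plane when it has one end, and a catenoid when it has two.
\item[(iii)] (Manzano~\cite[\S3]{Manzano}.) The geodesic curvature of $\partial O_i$ with respect to the normal pointing into $O_i$ is at least $\frac{1-4H^2}{4H}$.
\end{enumerate}

\section{Proof of Theorem~\ref{thm:classification}}

\subsection{The limit as $H\to0$}\label{sec:limit}
Consider any sequence $\Sigma\in\M_g(H)$ with $g\geq2$ fixed and $H\to0$. We omit the index and pass to subsequences freely. The letter $C$ stands for constants that do not depend on the index.

If $|\Omega|\leq2\pi$, the isoperimetric inequality gives $\sum L_i\geq|\Omega|$, against~\eqref{eqn:flux}. Hence all holes have area less than $2\pi$. Choose $q_i\in\partial O_i$. Since $L_i\leq8\pi H$, the hole $O_i$ lies in the disk $B(q_i,4\pi H)$, and $|\Omega|\to4\pi$. We may assume that
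\[c_i^H:=\frac{L_i}{2\pi H}\to c_i\geq0,\qquad\sum_ic_i=4.\]
In this subsection $\rho$ denotes the distance to $\{q_1,\dots,q_n\}$, and $\Lambda=128\pi$.

\begin{lemma}\label{lemma:gradient}
For each $j\geq1$, we have $|\nabla^ju|\leq C_jH\rho^{-j}$ wherever $\rho\geq\Lambda H$.
\end{lemma}

\begin{proof}
Let $\rho(q)\geq\Lambda H$ and $R=\rho(q)/4$, so that $B(q,2R)\subset\Omega$. Let $a$ and $b$ be the infimum and the supremum of $u$ on $B(q,R)$. For $R<s<2R$, the rotational $H$-graph over $B(q,s)$ with zero boundary values has height at most $C_0H$. By the maximum principle, $u$ takes on $\partial B(q,s)$ a value at most $a$ and a value at least $b-C_0H$.

Suppose that $\omega=b-a-C_0H$ is positive, and let $\bar u$ be the truncation of $u$ between $a$ and $a+\omega$. The integral of $|\nabla\bar u|$ over each of these circles is at least $\omega$. Using~\eqref{eqn:flux} and~\eqref{eqn:elementary} with $\varepsilon=32\pi H/R\leq 1$, we get
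\[\omega R\leq\int_{B(q,2R)}|\nabla\bar u|\leq4\pi R^2\varepsilon+\tfrac12\omega R.\]
Hence $b-a\leq CH\leq CR$. The interior gradient estimate~\cite{Spruck} bounds $|\nabla u|$ on $B(q,R/2)$, and the statement follows from Schauder estimates for $u-a$.
\end{proof}

\begin{lemma}\label{lemma:catenoid}
For each $K>0$ there is $C$ such that $u\leq CH$ wherever $\rho\leq KH$. If $c_i>0$, then the dilation of $\Sigma$ by $\frac1H$ about $(q_i,0)$ converges smoothly to a catenoid with vertical axis and neck radius $c_i$. In particular, $|q_i-q_j|/H\to\infty$ for all $j\neq i$ in that case.
\end{lemma}

\begin{proof}
By (i), the dilations about any $(q_i,0)$ converge to a non-empty properly embedded minimal surface $M\subset\R^3$ with finite total curvature. Take a large vertical cylinder containing all the holes that remain at finite distance. By Lemma~\ref{lemma:gradient}, outside this cylinder the dilations of $u$ either tend to $+\infty$ or converge smoothly to some $u_\infty\geq0$ whose gradient tends to zero at infinity. In the first case $M$ lies in the cylinder, which contradicts (ii). Thus $u\leq CH$ on any fixed large circle of the dilated picture. Comparison with a rotational $H$-graph extends the bound to the inside of the circle.

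If $c_i>0$, then $u_\infty$ has flux at least $2\pi c_i$, so it is positive and non-constant. Hence $M$ has exactly two ends, each of multiplicity one, and it is not a pair of planes. By (ii) it is a catenoid, and by (i) the convergence is smooth.
\end{proof}

\begin{lemma}\label{lemma:green}
There are numbers $b$ such that, wherever $\rho(q)\geq2\Lambda H$,
\[u(q)=Hb+H\sum_ic_i^H\log|q-q_i|+O\bigl(H^2/\rho(q)\bigr).\]
\end{lemma}

\begin{proof}
Extend $u$ by zero to $\s^2$ and set $Y=\nabla u-\nabla u/W$. In the sense of distributions,
\[\Delta u=-2H\,\mathbf 1_\Omega+\df s|_{\part\Omega}+\Div Y.\]
Integrate against the Green function $\frac1{2\pi}\log|q-\cdot\,|$. The first two terms give the stated expression, since the holes have diameter $O(H)$.

As for the third term, $|Y|\leq CH^3\rho^{-3}$ where $\rho\geq\Lambda H$. On the rest of the sphere, $\int|Y|\leq\int|\nabla u|\leq CH^2$ by Lemma~\ref{lemma:catenoid}, \eqref{eqn:flux} and~\eqref{eqn:elementary}. Hence $\int_{\s^2}|Y|\leq CH^2$, and the contribution of the complement of $B(q,\rho(q)/2)$ is $O(H^2/\rho(q))$. That of this disk is $O(H^3/\rho(q)^2)$.
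\end{proof}

\begin{proposition}\label{prop:limit}
We have $c_i=\frac4n$ for all $i$, and $(q_1,\dots,q_n)$ converges to an equilibrium.
\end{proposition}

\begin{proof}
For each $j$ there is a point $q$ with $\rho(q)\geq2\Lambda H$ and $|q-q_j|\leq CH$. Since $u(q)\leq CH$, Lemma~\ref{lemma:green} gives
\begin{equation}\label{eqn:heights}
\sum_ic_i^H\log\bigl(|q_i-q_j|+H\bigr)=-b+O(1),\qquad j=1,\dots,n.
\end{equation}
Let $d=\min\{|q_i-q_j|:c_i>0,\ j\neq i\}$, and assume that the minimum is attained for $i=1$. By Lemma~\ref{lemma:catenoid}, $d/H\to\infty$. Let $N$ be the set of indices $j$ for which $|q_j-q_1|/d$ is bounded; we may assume that this ratio diverges for the others. Note that $N$ has at least two elements.

\emph{Step 1: $c_j>0$ for all $j\in N$.} Suppose that $c_j=0$. By~\eqref{eqn:heights},
\[\sum_ic_i^H\log\frac{|q_i-q_j|+H}{|q_i-q_1|+H}=O(1).\]
The term $i=1$ equals $c_1^H\log\frac dH+O(1)$. The other terms with $c_i>0$ are bounded, because the two distances are at least $d$ and differ by at most $Cd$. In the terms with $c_i=0$, the quotient is at least $\frac{H}{Cd}$. Hence the sum is at least $(c_1-o(1))\log\frac dH-C$, which diverges. This is a contradiction.

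\emph{Step 2: balancing.} If $d\to0$, dilate $\s^2$ by $\frac1d$ about $q_1$, so that it converges to $\R^2$. Otherwise do not dilate. In both cases the points $q_j$ with $j\in N$ converge to distinct points $y_j$. By Lemmas~\ref{lemma:gradient} and~\ref{lemma:green}, $u/H$ converges smoothly away from these points, up to additive constants, to
\[U(y)=\sum_{j\in N}c_j\log|y-y_j|.\]
For any Killing field $Z$ of $\s^2$, equation~\eqref{eqn:cmc} implies that
\[(W-2Hu)Z-\langle Z,\nabla u\rangle\frac{\nabla u}W\]
is divergence-free. Along a level curve $\{u=t\}$ with unit normal $\eta$, its normal component is $(\frac1W-2Ht)\langle Z,\eta\rangle$, which tends to zero with $t$. Hence its flux vanishes across any circle $\gamma$ surrounding one hole. Recall that $\int_\gamma\langle Z,\eta\rangle=0$. Expanding $W$ and passing to the limit, we obtain for small circles about $y_i$
\[\int_\gamma\Bigl(\bigl(\tfrac12|\nabla U|^2-2\epsilon U\bigr)\langle Z,\eta\rangle-\langle Z,\nabla U\rangle\,\partial_\eta U\Bigr)=0.\]
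Here $\epsilon=1$ on the sphere, whereas in the plane $\epsilon=0$ and $Z$ is any constant field. As $\gamma$ shrinks, the integral tends to $-2\pi c_i\langle Z,\nabla V\rangle(y_i)$, where $V=U-c_i\log|y-y_i|$. Therefore
\begin{equation}\label{eqn:balance}
\sum_{j\in N,\,j\neq i}c_j\,\nabla_y\log|y-y_j|\,\Big|_{y=y_i}=0,\qquad i\in N.
\end{equation}
In the plane, \eqref{eqn:balance} fails at a vertex of the convex hull of the $y_j$. Thus $d$ is bounded below and $N=\{1,\dots,n\}$. Now~\eqref{eqn:heights} reads $c_j^H\log H=-b+O(1)$, so all the $c_j$ are equal, and~\eqref{eqn:balance} says that $(y_1,\dots,y_n)$ is an equilibrium.
\end{proof}

\begin{remark}\label{rmk:compact}
The equilibria form a compact set. Otherwise, dilating a sequence of them by the inverse of the least mutual distance would produce a planar solution of~\eqref{eqn:balance} with at least two points.
\end{remark}

\subsection{A boundary value problem on circle domains}\label{sec:bvp}
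Given $x\in\K$, let $z_i$ be a stereographic coordinate centered at $x_i$, in which the metric of $\s^2$ is $(1+\frac14|z_i|^2)^{-2}|\df z_i|^2$. Fix $\ell>0$ such that the disks $\{|z_i|\leq4\ell\}$ are disjoint for all $x\in\K$. Given $a\in[\frac1n,\frac3n]^n$ and a small $H>0$, we define
\[r_i=Ha_i,\qquad D=D(x,a)=\{|z_i|\geq r_i\text{ for all }i\}.\]
From now on, $\rho$ is the distance to $\{x_1,\dots,x_n\}$, $\eta$ is the conormal to $\partial D$, and constants do not depend on $H$, $x$ or $a$.

Let $\vartheta$ be a cutoff function with values in $[0,1]$, equal to $1$ on $[0,\ell]$ and to $0$ on $[2\ell,\infty]$. Set $\chi=1-\sum_i\vartheta(|z_i|)$. Let $\mathfrak c$ be the six-dimensional space of conformal vector fields of $\s^2$. For $f:D\to\R^3$, we define $\mathfrak m(f)\in\mathfrak c^*$ by
\[\mathfrak m(f)(Y)=\int_D\chi\langle f,Y\rangle.\]
Note that $\mathfrak m(\mathrm{id})=0$.

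Consider maps $X=(p,h):D\to\s^2\times\R$ with $h=0$ on $\partial D$, and the functional
\[\mathcal F(p,h)=\int_D\Bigl(\tfrac12|\df p|^2+\tfrac12|\df h|^2-2Hh\,J(p)\Bigr),\qquad J(p)=\langle p,p_1\times p_2\rangle.\]
The subscripts $1$ and $2$ denote derivatives in a positive orthonormal frame. Let $\tau(p)=\Delta p+|\df p|^2p$. The critical points of $\mathcal F$ under the constraint $\mathfrak m(p)=0$ satisfy
\begin{equation}\label{eqn:system}
\left\{\begin{aligned}
&\Delta h=-2HJ(p),&&h=0\text{ on }\partial D,\\
&\tau(p)+2H\,p\times(h_1p_2-h_2p_1)=\chi Z^\top,\quad&&\partial_\eta p=0\text{ on }\partial D,\\
&\mathfrak m(p)=0,
\end{aligned}\right.
\end{equation}
where $Z\in\mathfrak c$ is a Lagrange multiplier and $Z^\top=Z-\langle Z,p\rangle p$. If $X$ is a conformal immersion and $Z=0$, then the first two lines say that $X$ is an $H$-surface meeting $\s^2\times\{0\}$ orthogonally along its boundary.

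Let $\hat p:D\to\s^2$ be given by
\[z_i\longmapsto z_i+\vartheta(|z_i|)\,\frac{r_i^2}{\bar z_i}\]
on $\{|z_i|\leq2\ell\}$, and by the identity elsewhere. Then $\partial_\eta\hat p=0$, $\df\hat p$ is bounded, and $\mathfrak m(\hat p)=O(H^2)$. The tension of a map $z\mapsto f$ is proportional to $f_{z\bar z}-2\bar ff_zf_{\bar z}/(4+|f|^2)$, so $\tau(\hat p)=O(H^2/\rho)$. We will look for solutions of the form
\[p=\frac{\hat p+v}{|\hat p+v|},\qquad h=Hw,\qquad\langle v,\hat p\rangle=0,\qquad\partial_\eta v=0.\]

Let $\|f\|_{k,s}$ be the supremum over $q\in D$ of $\rho(q)^s$ times the $C^{k,1/2}$ norm of $f$ on $D\cap B(q,\rho(q)/2)$, after dilating this disk to unit size. For a $1$-form, this is applied to its components in an orthonormal frame of $\s^2$. We set
\[\|v\|=\sup|v|+\|\df v\|_{1,1/2}.\]
Let $\Pi$ be the orthogonal projection onto $\hat p^\perp$, and let $\mathcal Lv=\Pi\Delta v+|\df\hat p|^2v$.

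\begin{lemma}\label{lemma:linear}
The following holds for small $H$.
\begin{enumerate}
\item[(a)] If $w=0$ on $\partial D$, then $\|\df w\|_{1,1}\leq C(\|\Delta w\|_{0,2}+\|\Delta w\|_{L^1})$.
\item[(b)] The operator $(v,Z)\mapsto(\mathcal Lv-\chi\Pi Z,\mathfrak m(v))$ is invertible, and
\[\|v\|+|Z|\leq C\bigl(\|\mathcal Lv-\chi\Pi Z\|_{0,3/2}+|\mathfrak m(v)|\bigr).\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Splitting $\Delta w$ into its positive and negative parts and using the maximum principle, we get $\int_{\partial D}|\partial_\eta w|\leq\|\Delta w\|_{L^1}$. Thus the Laplacian of the extension of $w$ by zero is a measure of mass at most $2\|\Delta w\|_{L^1}$. The Green representation on $\s^2$ gives $\int_B|\df w|\leq Cs\|\Delta w\|_{L^1}$ for every disk $B$ of radius $s$. The claim follows from the Poincar\'e inequality and Schauder estimates on disks of radius comparable to $\rho$.

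(b) We first consider a function $f$ on $\{r\leq|z|\leq\ell\}$ with $|\Delta f|\leq|z|^{-3/2}$, $\partial_\eta f=0$ on $|z|=r$, and $|f|\leq1$ on $|z|=\ell$. Put $t=\log|z|$ and $t_0=\log r$. The mean $\bar f(t)$ of $f$ on circles satisfies $|\bar f''|\leq Ce^{t/2}$ and $\bar f'(t_0)=0$, so $|\bar f'|\leq Ce^{t/2}$. Where it is positive, the $L^2$ mean $\sigma(t)$ of $f-\bar f$ satisfies $\sigma''\geq\sigma-Ce^{t/2}$ and $\sigma'(t_0)=0$. Comparison with a multiple of $e^{t/2}+e^{3t_0/2-t}$ yields $\sigma\leq Ce^{t/2}$. Elliptic estimates give $|f|+|z|^{1/2}|\df f|\leq C$ for $|z|\leq\ell/2$, uniformly in $r$.

Apply this to the components of $v$. Since $\langle\Delta v,\hat p\rangle=-2\langle\df v,\df\hat p\rangle-\langle v,\Delta\hat p\rangle$, we have
\[\rho^{3/2}|\Delta v-\mathcal Lv|\leq C\rho^{3/2}(|v|+|\df v|)\leq C\rho\|v\|.\]
This can be absorbed where $\rho$ is small. Together with Schauder estimates, we obtain a fixed $s>0$ such that
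\begin{equation}\label{eqn:apriori}
\|v\|\leq C\Bigl(\|\mathcal Lv\|_{0,3/2}+\sup_{\rho\geq s}|v|\Bigr).
\end{equation}
Suppose that the estimate in (b) fails along a sequence $H\to0$, normalized by $\|v\|+|Z|=1$. In the limit we get a bounded vector field $v$ with $\mathfrak m(v)=0$ and $\mathcal L_0v=\chi Z$ away from $n$ points, where $\mathcal L_0$ is the Jacobi operator of the identity map of $\s^2$. The singularities are removable. The operator $\mathcal L_0$ is self-adjoint with kernel $\mathfrak c$, so $\int\chi|Z|^2=0$ and $Z=0$. Then $v\in\mathfrak c$, and $\mathfrak m(v)=0$ forces $v=0$. This contradicts~\eqref{eqn:apriori} and the normalization. Finally, the operator has Fredholm index zero, so it is invertible.
\end{proof}

\begin{proposition}\label{prop:solution}
There is $\varepsilon_0>0$ such that, for small $H$ and all $(x,a)$, the system~\eqref{eqn:system} has a unique solution with $\|v\|+|Z|\leq\varepsilon_0$. It satisfies
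\begin{equation}\label{eqn:estimates}
\|v\|+|Z|\leq CH^2,\qquad\|\df w\|_{1,1}\leq C.
\end{equation}
It depends smoothly on $(x,a)$, and on $\{|z_i|\geq\ell/2\text{ for all }i\}$ the derivatives of any order of $H^{-2}v$, $H^{-2}\df v$, $H^{-2}Z$ and $\df w$ with respect to $(x,a)$ are bounded uniformly in $H$.
\end{proposition}

\begin{proof}
If $\|v\|\leq1$, then $\|\df p\|_{1,1/2}+\|J(p)\|_{0,1}\leq C$. By Lemma~\ref{lemma:linear}(a), the first line of~\eqref{eqn:system} determines $w$ as a smooth function of $v$, with $\|\df w\|_{1,1}\leq C$. The rest of the system is equivalent to the vanishing of
\[\mathcal N(v,Z)=\Bigl(\Pi\bigl(\tau(p)+2H^2p\times(w_1p_2-w_2p_1)-\chi Z^\top\bigr),\ \mathfrak m(p)\Bigr).\]
Products of two factors $\df p$ are $O(\rho^{-1})$, and products of $\df w$ and $\df p$ are $O(\rho^{-3/2})$. Hence $\mathcal N$ is smooth for the norms in Lemma~\ref{lemma:linear}(b), with uniformly bounded derivatives. Moreover, $\mathcal N(0,0)=O(H^2)$, and the differential of $\mathcal N$ at $(0,0)$ differs by $O(H^2)$ from the operator in that lemma. The inverse function theorem gives existence, uniqueness and~\eqref{eqn:estimates}.

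To vary $(x,a)$, identify nearby domains by diffeomorphisms of the following kind. On $\{|z_i|\leq3\ell\}$ they are a rotation of $\s^2$ composed with a radial map supported in $\{|z_i|\leq2r_i\}$, and they are the identity outside the disks $\{|z_i|\leq4\ell\}$. Identify the bundles $\hat p^\perp$ by orthogonal projection. On the dilated disks that define our norms, these identifications depend smoothly on $(x,a)$, uniformly in $H$.

The parameter derivatives of the pulled-back Laplacian have no zero-order term and are supported where $\rho$ is comparable to $H$ or to $1$. They are therefore bounded operators for the norms in both parts of Lemma~\ref{lemma:linear}. By the explicit form of $\hat p$, the parameter derivatives of $\mathcal N(0,0)$ are $O(H^2)$. Differentiating $\mathcal N=0$ repeatedly, we find that all parameter derivatives of the pulled-back solution satisfy~\eqref{eqn:estimates}. The last assertion follows from this and interior estimates.
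\end{proof}

\subsection{The reduced energy}\label{sec:energy}
We now determine when the solution in Proposition~\ref{prop:solution} is conformal and has $Z=0$. Its Hopf differential is $\Phi\,\df z^2$, where $\Phi=\langle p_z,p_z\rangle+h_z^2$. When we compute $\Phi_{\bar z}$ from~\eqref{eqn:system}, the terms containing $H$ cancel. If the metric of $\s^2$ is $\lambda|\df z|^2$, this leaves
\begin{equation}\label{eqn:dbar}
\Phi_{\bar z}=\tfrac12\lambda\chi\langle Z,p_z\rangle.
\end{equation}
Thus $\Phi$ is holomorphic on $\{r_i\leq|z_i|\leq\ell\}$. The boundary conditions make $z_i^2\Phi$ real on $|z_i|=r_i$, so
\begin{equation}\label{eqn:laurent}
\Phi=\sum_{k\in\mathbb Z}\varphi_{i,k}\,z_i^{k-2},\qquad\varphi_{i,-k}=r_i^{2k}\,\overline{\varphi_{i,k}}.
\end{equation}
Define $\alpha_i=H^{-2}\varphi_{i,0}\in\R$ and $\beta_i=H^{-2}\varphi_{i,1}\in\mathbb C$.

\begin{lemma}\label{lemma:conformal}
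For small $H$, we have $|Z|\leq CH^2(|\alpha|+|\beta|)$. If $\alpha=\beta=0$, then $Z=0$ and $\Phi\equiv0$.
\end{lemma}

\begin{proof}
Write $Z=\xi\,\partial_z+\bar\xi\,\partial_{\bar z}$. In each coordinate $z_i$, the function $\xi$ is a quadratic polynomial. Apply Stokes' theorem to the $1$-form $\Phi\xi\,\df z$. The boundary terms only involve $\varphi_{i,-1}$, $\varphi_{i,0}$ and $\varphi_{i,1}$, so~\eqref{eqn:dbar} gives
\[\int_D\chi\langle Z,\df p(Z)\rangle\leq CH^2(|\alpha|+|\beta|)\,|Z|.\]
The first claim follows because $p$ is $C^1$-close to the identity on the support of $\chi$.

If $\alpha=\beta=0$, then $Z=0$ and $\Phi\,\df z^2$ is holomorphic on $D$. Its principal part at $x_i$ is $P_i=\sum_{k\geq2}\varphi_{i,-k}z_i^{-k-2}\,\df z_i^2$, which is holomorphic at $z_i=\infty$. Hence $\Phi\,\df z^2-\sum_iP_i$ extends holomorphically to $\s^2$, and so it vanishes. Let $M$ be the maximum of $|\Phi|$ on the circles $|z_i|=\ell$. By Cauchy's estimates and~\eqref{eqn:laurent}, $|\varphi_{i,-k}|\leq Mr_i^{2k}\ell^{2-k}$. It follows that $M\leq CH^4M$, so $M=0$.
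\end{proof}

\begin{lemma}\label{lemma:asymptotics}
As $H\to0$, we have, in the $C^\infty$ topology with respect to $(x,a)$,
\[\alpha_i\to\frac4{n^2}-a_i^2,\qquad\beta_i\to-\frac{16}{n^2}\,\frac{\partial\E}{\partial z_i}.\]
\end{lemma}

\begin{proof}
We can compute $\alpha_i$ and $\beta_i$ by contour integrals on $|z_i|=\ell$. By Proposition~\ref{prop:solution}, all their derivatives are uniformly bounded, so it suffices to prove uniform convergence.

By~\eqref{eqn:estimates}, $J(p)$ is bounded and tends to $1$ in $L^1$. The Laplacian of the extension of $w$ by zero is $-2J(p)\mathbf 1_D$ plus measures on the circles $|z_i|=r_i$. These measures have density $O(1/H)$. Let $2\pi\gamma_i$ be their total masses, so that $\sum\gamma_i\to4$. Evaluating the Green representation on the $i$-th circle, where $w=0$, we see that $\gamma_i\log H$ is independent of $i$ up to a bounded error. Hence $\gamma_i\to\frac4n$, and $\df w\to\df U$ locally uniformly away from the $x_i$, where $U=\frac4n\sum_j\log|\cdot-\,x_j|$.

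Fix a small $s>0$ and write $z=z_i$. On $|z|=s$ we have $\langle\hat p_z,\hat p_z\rangle=-r_i^2z^{-2}+O(H^2)$, and replacing $\hat p$ with $p$ changes this by $O(H^2s^{-1/2})$. Also,
\[U_z^2=\frac{4}{n^2z^2}-\frac{16}{n^2z}\,\frac{\partial\E}{\partial z_i}+O(1).\]
Therefore, as $H\to0$,
\[H^{-2}\Phi=\Bigl(\frac4{n^2}-a_i^2\Bigr)\frac1{z^2}-\frac{16}{n^2z}\,\frac{\partial\E}{\partial z_i}+O(s^{-1/2})+o(1).\]
Integrate this against $z\,\df z$ and $\df z$, let $H\to0$, and then let $s\to0$.
\end{proof}

Let $F(x,a)$ be the value of $\mathcal F$ at our solution. When $(x,a)$ varies, the first variation of $F$ has an interior term and a boundary term. By~\eqref{eqn:system}, the interior term is $-\int\chi\langle Z,\dot p\rangle$, which equals $\int\dot\chi\langle Z,p\rangle$ because $\mathfrak m(p)=0$ is preserved.

Suppose that the circle $z_i=r_ie^{\mathrm i\theta}$ moves with radial velocity $V$. Since $\partial_\eta p=0$ and $h=0$ on it, it contributes
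\[\frac12\int_0^{2\pi}V\bigl(|X_r|^2-r_i^{-2}|X_\theta|^2\bigr)r_i\,\df\theta=\frac2{r_i}\int_0^{2\pi}Vz_i^2\Phi\,\df\theta.\]
If $x_i$ has velocity $\dot z_i$ in the coordinate $z_i$, then $V=H\dot a_i+(1+\frac14r_i^2)\operatorname{Re}(\dot z_ie^{-\mathrm i\theta})$. Thus
\begin{equation}\label{eqn:dF}
\frac{\dot F}{4\pi H^2}=\sum_i\Bigl(\alpha_i\frac{\dot a_i}{a_i}+\bigl(1+\tfrac14r_i^2\bigr)\operatorname{Re}(\beta_i\dot z_i)\Bigr)+\frac1{4\pi H^2}\int_D\dot\chi\,\langle Z,p-\mathrm{id}\rangle.
\end{equation}
The last term does not involve $\dot a$. As $p-\mathrm{id}=O(H^2)$ on the support of $\dot\chi$, this term tends to zero with all its derivatives, and by Lemma~\ref{lemma:conformal} it is bounded by $CH^2(|\alpha|+|\beta|)|\dot x|$. Hence, for small $H$, the point $(x,a)$ is critical for $F$ if and only if $\alpha=\beta=0$.

By Lemma~\ref{lemma:asymptotics}, the equation $\alpha=0$, which is equivalent to $\partial_aF=0$, has a unique solution $a=a_H(x)$. It converges smoothly to $(\frac2n,\dots,\frac2n)$. Define
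\[\E_H(x)=-\frac{n^2}{32\pi H^2}\,F(x,a_H(x))+\text{const},\]
where the constant on each component of $\K$ is chosen so that $\E_H-\E$ has zero mean. By~\eqref{eqn:dF} and Lemma~\ref{lemma:asymptotics}, $\E_H\to\E$ smoothly. The whole construction commutes with $\mathrm O(3)$ and with permutations, so $\E_H$ is invariant. This proves (a). We have also shown that
\begin{equation}\label{eqn:critical}
\alpha(x,a)=\beta(x,a)=0\iff a=a_H(x)\text{ and }\df\E_H(x)=0.
\end{equation}

\subsection{The bijection}\label{sec:bijection}
It remains to prove (b) and (c).

\medskip
\noindent\textbf{Step 1 (critical points give embedded surfaces).}
Let $x$ be critical for $\E_H$ and let $a=a_H(x)$. By Lemma~\ref{lemma:conformal}, $X=(p,h)$ is weakly conformal and $Z=0$. Since $|\df\hat p|$ is bounded below and $|\df p-\df\hat p|\leq CH^{3/2}$, the map $X$ is an immersion. Reflection in $\s^2\times\{0\}$ extends it to a smooth immersed $H$-surface $\Sigma_{H,x}$ of genus $n-1$.

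Put $z_i=H\zeta$. As $H\to0$, the function $w$ subconverges to a harmonic function on $\{|\zeta|\geq\frac2n\}$. This function vanishes on the boundary and has gradient $O(1/|\zeta|)$ and flux $\frac{8\pi}n$, so it is $\frac4n\log\frac{n|\zeta|}2$. Hence the dilation of $X$ by $\frac1H$ converges to
\begin{equation}\label{eqn:catenoid}
\zeta\longmapsto\Bigl(\zeta+\frac4{n^2\bar\zeta},\ \frac4n\log\frac{n|\zeta|}2\Bigr),
\end{equation}
which is half of a catenoid with neck radius $\frac4n$. Since $|h|\leq CH|\log H|$, this proves (c).

In particular, $X$ is injective on $\{r_i\leq|z_i|\leq4r_i\}$, and $h>0$ there except on $\partial D$. On $D'=\{|z_i|\geq2r_i\text{ for all }i\}$, the map $\hat p$ is uniformly bi-Lipschitz, so $p$ is injective and $J(p)>0$. Then $h$ is superharmonic on $D'$, and hence positive. Finally, $p$ maps $\{|z_i|\leq2r_i\}$ and $\{|z_i|\geq4r_i\}$ to disjoint sets, because $p-\hat p=O(H^2)$. Thus $X$ is injective with $h>0$ in the interior of $D$, and $\Sigma_{H,x}\in\M_g(H)$.

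\medskip
\noindent\textbf{Step 2 (normalization and injectivity).}
Consider a sequence of circle domains whose circles shrink to distinct points $y_1,\dots,y_n$, and maps $p$ on them converging smoothly to the identity away from these points. Given a M\"obius transformation $T$ close to the identity, $p\circ T$ is defined on a new circle domain. Let $\mathfrak m_T$ be the constraint associated with its centers.

On a fixed neighborhood of the identity, the maps $T\mapsto\mathfrak m_T(p\circ T)$ converge in $C^1$. The limit vanishes at the identity, where its differential is the isomorphism $\mathfrak m:\mathfrak c\to\mathfrak c^*$. Consequently, there is eventually a unique $T$ in a fixed neighborhood of the identity such that $\mathfrak m_T(p\circ T)=0$, and $T\to\mathrm{id}$.

Suppose now that $\Sigma_{H,x}=\Sigma_{H,x'}$ along a sequence $H\to0$. The two parametrizations of the upper half differ by a conformal map between circle domains, which is a M\"obius transformation $T$ by Koebe's theorem. As $p$ and $p'$ tend uniformly to the identity, so does $T$. Both maps satisfy the constraint, so eventually $T=\mathrm{id}$, and $x=x'$ up to permutation.

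\medskip
\noindent\textbf{Step 3 (surjectivity).}
Take any sequence $\Sigma\in\M_g(H)$ with $H\to0$. It suffices to show that a subsequence consists of surfaces $\Sigma_{H,x}$. By Proposition~\ref{prop:limit} and Lemma~\ref{lemma:catenoid}, there are configurations $x^0$, converging to an equilibrium, such that the dilation of $\Sigma_+$ about $(x_i^0,0)$ converges smoothly to the image of~\eqref{eqn:catenoid}. Let $D^0=D(x^0,(\frac2n,\dots,\frac2n))$, and let $\hat p^0$ be the corresponding map.

Define $\Psi=(\hat p^0,u\circ\hat p^0)$ where $|z_i|\geq\frac{4H}n$ for all $i$. Its dilations converge to~\eqref{eqn:catenoid}. We extend it to a diffeomorphism $\Psi:D^0\to\Sigma_+$ in such a way that this convergence is smooth up to the boundary. Let $\mu$ be the Beltrami coefficient of the metric induced by $\Psi$. Then $\mu\to0$ uniformly on $\{\rho\leq KH\}$ for every $K$, and $|\mu|\leq CH^2/\rho^2$ by Lemma~\ref{lemma:gradient}. Hence
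\begin{equation}\label{eqn:beltrami}
\sup_{D^0}|\mu|\to0,\qquad\int_{D^0}\frac{|\mu|}{\rho^2}\to0.
\end{equation}

Extend $\mu$ to $\s^2$ invariantly under the inversions in the circles of $\partial D^0$. Solving the Beltrami equation, we obtain $(1+o(1))$-quasiconformal maps $\psi:\s^2\to\s^2$, which we normalize to converge uniformly to the identity. They conjugate these inversions to anticonformal involutions, so $D=\psi(D^0)$ is a circle domain. The map
\[X=(p,h)=\Psi\circ\psi^{-1}:D\to\Sigma_+\]
is conformal. Moreover, $p$ tends to the identity uniformly, and smoothly away from the limit points.

As the dilatation tends to $1$, the image under $\psi$ of each circle $|z_i|=s$, with $\frac{2H}n\leq s\leq\ell$, lies at distance $(1+o(1))R(s)$ from $\psi(x_i^0)$ in the coordinate $z_i$, for some $R(s)$. The length--area inequality~\cite[Ch.~V, \S6]{LV} says that $\psi$ changes the modulus of $\{s<|z_i|<\ell\}$ by at most $C\int|\mu|\rho^{-2}$. By~\eqref{eqn:beltrami}, it follows that $R(s)/s\to1$ uniformly in $s$. In particular, $D=D(x,a)$ with $x-x^0\to0$ and $a_i\to\frac2n$.

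We claim that $\|\df p\|_{1,0}\leq C$. Take any scales $s\to0$ with $s\geq\frac{2H}n$, and dilate by $\frac1s$ about $x_i^0$ and $\psi(x^0_i)$. Then $\psi$ subconverges to a rotation of the plane. After vertical translations, $\Psi$ subconverges smoothly on annuli to a conformal parametrization of part of a plane or a catenoid, by Lemmas~\ref{lemma:gradient} and~\ref{lemma:catenoid}. So the dilations of $X$, extended across $\partial D$ by reflection, subconverge uniformly. Being conformal maps into smoothly converging surfaces, they subconverge smoothly. This proves the claim.

By Step 2, composing with M\"obius transformations that tend to the identity, we can also achieve $\mathfrak m(p)=0$. Then $X$ solves~\eqref{eqn:system} with $Z=0$. The field $v=p/\langle p,\hat p\rangle-\hat p$ satisfies $\|\df v\|_{1,0}\leq C$. It tends to zero uniformly, and smoothly away from the limit points, so $\|v\|\to0$. Hence $X$ is eventually the solution given by Proposition~\ref{prop:solution}. Since $X$ is conformal, $\alpha=\beta=0$. By~\eqref{eqn:critical}, $x$ is critical for $\E_H$ and $\Sigma=\Sigma_{H,x}$. This finishes the proof of Theorem~\ref{thm:classification}.\qed

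\subsection{Proof of Corollary~\ref{cor:uniqueness}}
If an equilibrium is nondegenerate, the implicit function theorem on a slice transverse to its orbit gives exactly one nearby critical orbit of $\E_H$. Also, the minimizers of $\E_H$ on $\K$ approach those of $\E$, so they are interior points. This proves (c).

For (d), consider the configurations on which $G$ acts by the given permutations. They are the fixed points of a finite group of isometries preserving $\E$ and $\E_H$. The minimum of $\E$ on this set is a critical value of $\E$, so it is less than $E$. Hence $\E_H$ has an interior minimum on the part of this set contained in $\K$, and this point is critical for $\E_H$ by symmetry.

For (a) and (b), it suffices to list the equilibria and check that they are nondegenerate. An equilibrium satisfies
\[\sum_{j\neq i}\frac{x_i-x_j}{|x_i-x_j|^2}=\frac{n-1}2\,x_i,\qquad i=1,\dots,n,\]
and adding these equations gives $\sum x_i=0$. If $n=3$, the points therefore form an equilateral triangle on a great circle.

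If $n=4$, the vectors $x_1+x_2$, $x_1+x_3$ and $x_1+x_4$ are mutually orthogonal. In some orthonormal frame, the points are then $(a,b,c)$, $(a,-b,-c)$, $(-a,b,-c)$ and $(-a,-b,c)$. Up to a constant, $\E=-2\log((1-a^2)(1-b^2)(1-c^2))$. At a critical point, the non-zero numbers among $a,b,c$ have equal squares, and at most one of them vanishes. This leaves the equatorial square and the regular tetrahedron.

At the regular equatorial $n$-gon, let $\theta_i$ and $t_i$ be the variations of the longitudes and latitudes. The quadratic part of $\E$ is
\[Q(\theta)-Q(t)+\frac{n-1}2\sum_it_i^2,\qquad Q(t)=\sum_{i<j}\frac{(t_i-t_j)^2}{4\sin^2\frac{\pi(i-j)}n}.\]
The eigenvalues of $Q$ are $\frac12k(n-k)$ for $0\leq k<n$. The kernel consists of the mode $k=0$ for $\theta$ and the modes $k=1$ and $k=n-1$ for $t$. It has dimension three, so the polygon is nondegenerate for every $n\geq3$.

At the tetrahedron, put $s_{ij}=\langle x_i,x_j\rangle+\frac13$. Up to a constant and cubic terms in the $s_{ij}$, the energy is a positive combination of $\sum s_{ij}=\frac12|\sum x_i|^2$ and $\sum s_{ij}^2$. Thus the kernel of the Hessian preserves all the $s_{ij}$ to first order, and it consists of infinitesimal rotations.\qed

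\section{Proof of Theorem~\ref{thm:compactness}}

Take $\Sigma_k\in\M_g(H_k)$ with $H_k\to H\in(0,\frac12)$. These surfaces lie in a compact slab, and (i) applies. It suffices to show that $m=1$ at every point $P$ of the limit, for then the convergence is smooth and the limit is embedded. Assume that $m\geq2$ at $P$.

The regions between consecutive sheets are alternately limits of the inside and of the outside of $\Sigma_k$. If the region between two sheets $f_1\leq f_2$ came from the inside, their mean curvature vectors would point towards each other. Then $\Delta(f_2-f_1)=-4H<0$ at $P$, where $f_2-f_1$ has a minimum, which is impossible. Hence $m=2$, with the outside between the sheets and the inside beyond both of them.

The inside of $\Sigma_k$ meets vertical lines in intervals, so the tangent plane at $P$ must be vertical. Suppose that $P\notin\s^2\times\{0\}$. The angle function of each sheet is a Jacobi function that does not change sign and vanishes at $P$, so it vanishes identically. Continuing this argument along the vertical line through $P$, the limit would contain a vertical half-line. This contradicts the height bound.

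Therefore $P\in\s^2\times\{0\}$, and the sheets cut this slice in two curves tangent at $P$. Let $\mathcal R$ be the closed region between these curves. A subsequence of holes converges to a convex set $O$ that contains the part of $\mathcal R$ on one side of $P$, and that lies in $\mathcal R$ around $P$. By (iii), the curvature of the boundaries of the holes is bounded below by a positive constant. As $O$ is not a point, it has non-empty interior. Then $O$ contains a sector of positive angle with vertex $P$, which does not fit between two tangent curves. This contradiction proves the theorem.\qed

\section{Proof of Theorem~\ref{thm:gap}}

Let $\Sigma\in\M_g(H)$ and $\kappa=4H^2+1$. Let $\df s^2$ be the induced metric of $\Sigma$, and $*$ its Hodge star.

\begin{lemma}\label{lemma:cone}
The metric $\df s_*^2=\df s^2-(*\df h)^2$ on the interior of $\Sigma_+$ has constant curvature $\kappa$. Its completion is a sphere with one conical point for each hole, of angle
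\[2\pi t_i=2HL_i+2\pi-A_i.\]
\end{lemma}

\begin{proof}
By Daniel's correspondence~\cite{Daniel}, $\Sigma_+$ is locally isometric to a minimal surface of the Berger sphere $\mathbb E(\kappa,H)$. The angle function is preserved, and the tangential part of the vertical Killing field is rotated by $\frac\pi2$. Since $\nu>0$, the projection of this minimal surface to $\s^2(\kappa)$ is a local diffeomorphism, and $\df s_*^2$ is the metric it induces.

Let $(s,y)$ be Fermi coordinates of $\Sigma$ along $\partial O_i$. Both $h$ and $\nu$ are odd in $y$, so $h=y+O(y^3)$ and $\nu=k(s)y+O(y^3)$. Here $k$ is the principal curvature in the vertical direction, which is positive by Hopf's lemma. It equals $2H$ plus the geodesic curvature of $\partial O_i$. Now
\[\df s_*^2=\frac{\df h^2+\nu^2(*\df h)^2}{1-\nu^2}=(1+O(y))\bigl(\df y^2+y^2k(s)^2\df s^2\bigr),\]
where the last $\df s$ is the line element of $\partial O_i$. Hence $\partial O_i$ collapses to a conical point of angle $\int k\,\df s$. The Gau\ss--Bonnet formula on $O_i$ gives its value.
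\end{proof}

Assume that a rotation preserves $\Sigma$ and permutes its $n=g+1\geq3$ holes cyclically. Its $n$-th power fixes a point in each hole, so the rotation has order $n$. Its two fixed points lie in $\Omega$. All holes have the same values $L$, $A$ and $t$. From $nL=2H|\Omega|$ and $nA=4\pi-|\Omega|$ we obtain
\begin{equation}\label{eqn:area}
\kappa\omega=1+\tfrac n2(t-1),\qquad\text{where }\omega=\frac{|\Omega|}{4\pi}<1.
\end{equation}

The quotient of $\kappa\,\df s_*^2$ by the rotation is a metric of curvature one on the sphere, with conical angles $\frac{2\pi}n$, $\frac{2\pi}n$ and $2\pi t$. It is known~\cite{UY,Eremenko} that the half-angles $B_1,B_2,B_3$ of such a metric satisfy
\[\cos^2B_1+\cos^2B_2+\cos^2B_3+2\cos B_1\cos B_2\cos B_3\leq1,\]
with equality only if some $B_j$ is a multiple of $\pi$. In our case this reads
\[(\cos\pi t+1)\bigl(\cos\pi t+\cos\tfrac{2\pi}n\bigr)\leq0,\]
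with equality only if $t$ is an integer. Hence $t$ is at distance less than $\frac2n$ from an odd integer, and there are two cases.

If $t>3-\frac2n$, then~\eqref{eqn:area} gives $\kappa>\kappa\omega>n$, that is, $4H^2>g$.

If $t<1+\frac2n$, then~\eqref{eqn:area} gives $\omega<\frac2\kappa$. The isoperimetric inequality $L^2\geq A(4\pi-A)$ for a hole is equivalent to
\[\kappa\omega^2+(n-2)\omega\geq n-1.\]
Therefore $\frac{2n}\kappa>n-1$, that is, $4H^2<1+\frac2g$.

Neither case is compatible with $1+\frac2g\leq4H^2\leq g$.\qed

\begin{thebibliography}{99}

\bibitem{AR}
U.~Abresch and H.~Rosenberg.
\newblock A Hopf differential for constant mean curvature surfaces in $\s^2\times\R$ and $\mathbb H^2\times\R$.
\newblock \emph{Acta Math.}, \textbf{193} (2004), 141--174.

\bibitem{AL}
B.~Andrews and H.~Li.
\newblock Embedded constant mean curvature tori in the three-sphere.
\newblock \emph{J.~Differential Geom.}, \textbf{99} (2015), 169--189.

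\bibitem{BST}
T.~Bourni, B.~Sharp, and G.~Tinaglia.
\newblock CMC hypersurfaces with bounded Morse index.
\newblock \emph{J.~Reine Angew.~Math.}, \textbf{786} (2022), 175--203.

\bibitem{Brendle}
S.~Brendle.
\newblock Embedded minimal tori in $S^3$ and the Lawson conjecture.
\newblock \emph{Acta Math.}, \textbf{211} (2013), 177--190.

\bibitem{BP}
A.~Butscher and F.~Pacard.
\newblock Doubling constant mean curvature tori in $S^3$.
\newblock \emph{Ann.~Sc.~Norm.~Super.~Pisa Cl.~Sci.~(5)}, \textbf{5} (2006), 611--638.

\bibitem{CMT}
J.~Castro-Infantes, J.~M.~Manzano, and F.~Torralbo.
\newblock Conjugate Plateau constructions in product spaces.
\newblock arXiv:2203.13162.

\bibitem{CS}
H.~I.~Choi and R.~Schoen.
\newblock The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature.
\newblock \emph{Invent.~Math.}, \textbf{81} (1985), 387--394.

\bibitem{ChuStern}
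A.~C.-P.~Chu and D.~Stern.
\newblock Minimal surface doublings and electrostatics for Schr\"odinger operators.
\newblock Preprint, 2025.

\bibitem{Courant}
R.~Courant.
\newblock \emph{Dirichlet's principle, conformal mapping, and minimal surfaces}.
\newblock Interscience, New York, 1950.

\bibitem{Daniel}
B.~Daniel.
\newblock Isometric immersions into 3-dimensional homogeneous manifolds.
\newblock \emph{Comment.~Math.~Helv.}, \textbf{82} (2007), 87--131.

\bibitem{Eremenko}
A.~Eremenko.
\newblock Metrics of positive curvature with conic singularities on the sphere.
\newblock \emph{Proc.~Amer.~Math.~Soc.}, \textbf{132} (2004), 3349--3355.

\bibitem{GKS}
K.~Gro\ss e-Brauckmann, R.~Kusner, and J.~M.~Sullivan.
\newblock Coplanar constant mean curvature surfaces.
\newblock \emph{Comm.~Anal.~Geom.}, \textbf{15} (2007), 985--1023.

\bibitem{Kapouleas}
N.~Kapouleas.
\newblock Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I.
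\newblock \emph{J.~Differential Geom.}, \textbf{106} (2017), 393--449.

\bibitem{LV}
O.~Lehto and K.~I.~Virtanen.
\newblock \emph{Quasiconformal mappings in the plane}.
\newblock Second edition, Springer, 1973.

\bibitem{Manzano}
J.~M.~Manzano.
\newblock Estimates for constant mean curvature graphs in $M\times\R$.
\newblock \emph{Rev.~Mat.~Iberoam.}, \textbf{29} (2013), 1263--1281.

\bibitem{MT}
J.~M.~Manzano and F.~Torralbo.
\newblock Compact embedded surfaces with constant mean curvature in $\s^2\times\R$.
\newblock arXiv:1802.04070.

\bibitem{MT2}
J.~M.~Manzano and F.~Torralbo.
\newblock Horizontal Delaunay surfaces with constant mean curvature in $\s^2\times\R$ and $\mathbb H^2\times\R$.
\newblock arXiv:2007.06882.

\bibitem{Schoen}
R.~Schoen.
\newblock Uniqueness, symmetry, and embeddedness of minimal surfaces.
\newblock \emph{J.~Differential Geom.}, \textbf{18} (1983), 791--809.

\bibitem{Smale}
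S.~Smale.
\newblock Mathematical problems for the next century.
\newblock \emph{Math.~Intelligencer}, \textbf{20} (1998), no.~2, 7--15.

\bibitem{Spruck}
J.~Spruck.
\newblock Interior gradient estimates and existence theorems for constant mean curvature graphs in $M^n\times\R$.
\newblock \emph{Pure Appl.~Math.~Q.}, \textbf{3} (2007), 785--800.

\bibitem{Traizet}
M.~Traizet.
\newblock A balancing condition for weak limits of families of minimal surfaces.
\newblock \emph{Comment.~Math.~Helv.}, \textbf{79} (2004), 798--825.

\bibitem{UY}
M.~Umehara and K.~Yamada.
\newblock Metrics of constant curvature $1$ with three conical singularities on the $2$-sphere.
\newblock \emph{Illinois J.~Math.}, \textbf{44} (2000), 72--94.

\bibitem{White}
B.~White.
\newblock Curvature estimates and compactness theorems in $3$-manifolds for surfaces that are stationary for parametric elliptic functionals.
\newblock \emph{Invent.~Math.}, \textbf{88} (1987), 243--256.

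\end{thebibliography}
\end{document}
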